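\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\al{\alpha}
\def\be{\beta}
\def\om{\omega}
\def\si{\sigma}
\def\la{\lambda}
\def\La{\Lambda}
\def\Ga{\Gamma}
\def\Om{\Omega}
\def\cd{\partial}
\def\E{\mathcal E}
\def\R{\mathbb R}
\def\div{\operatorname{div}}
\def\rot{\operatorname{rot}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\proofof}[1]{\medskip\noindent{\bf Proof of #1:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title{On the Second Derivatives of Weak Solutions to the Navier--Stokes System with the No-Slip Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for positive times, every finite energy weak solution of the three-dimensional Navier--Stokes system in a smooth bounded domain has second derivatives in $L_{4/3}$ up to the boundary, vorticity bounded in $L_1$, and integrable second derivatives of the pressure. The endpoint exponent $4/3$ is also reached for the Cauchy problem.
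\end{abstract}

\section{Introduction}

Let $\Om\subset\R^3$ be a bounded domain with boundary $S$ of class $C^\infty$ and outer normal $\nu$. Put $Q_T=\Om\times(0,T)$ and $S_T=S\times(0,T)$. We are interested in the summability of higher derivatives of solutions to the Navier--Stokes system
\begin{equation}
\left.\begin{gathered}
\cd_t v+(v\cdot\nabla)v-\Delta v+\nabla p=0\\ \div v=0
\end{gathered}\ \right\}\quad\mbox{in }Q_T,
\label{NS}
\end{equation}
\begin{equation}
v|_{S_T}=0,\qquad v|_{t=0}=v_0.
\label{BC}
\end{equation}
The vorticity is denoted by $\om=\rot v$, and $V$ is the space of solenoidal fields in $W^1_2(\Om)$ with zero trace.

\medskip\noindent{\bf Definition:} A field $v$ is a {\it weak solution} of (\ref{NS}), (\ref{BC}) if
\begin{itemize}
\item[1)] $v\in L_\infty(0,T;L_2(\Om))\cap L_2(0,T;V)$,
\item[2)] $t\mapsto v(\cdot,t)$ is weakly continuous in $L_2(\Om)$ and $v(\cdot,0)=v_0$,
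\item[3)] for every solenoidal $\eta\in C_0^\infty(Q_T)$
$$
\int_{Q_T}\Big(-v\cdot\cd_t\eta+(\nabla v-v\otimes v):\nabla\eta\Big)\,dxdt=0.
$$
\end{itemize}
The same definition is used for $\Om=\R^3$. No energy inequality, global or local, is required. In particular, all Leray--Hopf solutions are included.

\medskip
We write $L_{s,l}(Q_T)=L_l(0,T;L_s(\Om))$ and $W^{1,0}_s(Q_T)=L_s(0,T;W^1_s(\Om))$. The space $W^{2,1}_s(Q_T)$ consists of the functions $u$ with $u,\nabla u,\nabla^2u,\cd_tu\in L_s(Q_T)$. Lorentz spaces carry upper indices, $L^{s,r}$. The Besov spaces $B^\be_{q,q}$ are abbreviated to $B^\be_q$, and $\dot B^\be_q$ are their homogeneous versions. In a smooth bounded domain, for $1<q\le2$, $0<\be<1$ and $k=0,1$, one has (see \cite{Triebel})
\begin{equation}
B^{k+2\be}_q=(W^k_q,W^{k+2}_q)_{\be,q},\qquad B^2_q\hookrightarrow W^2_q.
\label{Besov}
\end{equation}
For $v_0\in V$ we set
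$$
\E=1+\|\nabla v_0\|^2_{L_2(\Om)}+\|v\|^2_{L_{2,\infty}(Q_T)}+\|\nabla v\|^2_{L_2(Q_T)}.
$$
Unless stated otherwise, constants $c$ depend only on $\Om$, $T$ and the exponents involved.

The function $f=-(v\cdot\nabla)v$ satisfies $\|f\|_{L_{5/4}(Q_T)}\le c\,\E$. Therefore the coercive estimates and the uniqueness theorem for the Stokes problem give the following classical result, see \cite{Lad}, \cite{Sol}, \cite{GS}.

\begin{theorem}\label{Known}
Let $v$ be a weak solution with $v_0\in V$. Then there is a pressure $p$ with zero mean over $\Om$ such that (\ref{NS}) holds a.e. and
$$
\|v\|_{W^{2,1}_{5/4}(Q_T)}+\|p\|_{W^{1,0}_{5/4}(Q_T)}\le c\,\E.
$$
If $f$ is extended by zero to $t>T$, then $(v,p)$ extends to $\Om\times(0,\infty)$, in the same classes, as a solution of the Stokes problem with right-hand side $f$.
\end{theorem}

\section{Main Results}

We establish three theorems.

\begin{theorem}\label{Main1}
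Let $v$ be a weak solution with $v_0\in V$. Then
$$
\|\rot v\|_{L_{1,\infty}(Q_T)}+\|\nabla^2p\|_{L_1(Q_T)}\le c\,\E.
$$
\end{theorem}

\begin{theorem}\label{Main2}
Let $v$ be a weak solution with $v_0\in V$. Then
\begin{equation}
\int_{Q_T}|\nabla^2v|^{4/3}\,dxdt\le c\,\E.
\label{43}
\end{equation}
More generally, for every $q\in(1,2)$
\begin{equation}
\int_0^T\|v(\cdot,t)\|^q_{B^{4/q-1}_q(\Om)}\,dt\le c\,\E.
\label{Scale}
\end{equation}
\end{theorem}

\begin{theorem}\label{Main3}
Let $v$ be a weak solution in $\R^3\times(0,T)$ with $v_0\in L_2(\R^3)$, and let $q\in(1,2)$. Then $v\in L_q(t_0,T;B^{4/q-1}_q(B))$ for every ball $B$ and every $t_0>0$. In particular, $\nabla^2v\in L_{4/3}(B\times(t_0,T))$. If also $v_0\in\dot B^{2/q-1}_q(\R^3)$, then
\begin{equation}
\int_0^T\|v(\cdot,t)\|^q_{\dot B^{4/q-1}_q}\,dt\le c(q)\Big(\int_0^T\!\!\int_{\R^3}|\nabla v|^2\,dxdt+\|v_0\|^q_{\dot B^{2/q-1}_q}\Big).
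\label{Cauchy}
\end{equation}
\end{theorem}

Any weak solution belongs to $V$ at almost every moment. So for data in $L_2(\Om)$ the norms in Theorems \ref{Main1} and \ref{Main2} are finite on $\Om\times(t_0,T)$ for every $t_0>0$. The exponent $4/3$ is the only one for which the integral in (\ref{43}) scales like the energy.

\medskip
Estimates of this kind have been studied mostly in the absence of a boundary. P.~Constantin \cite{Con} constructed periodic weak solutions with $\om\in L_{1,\infty}$ and $\nabla^2v\in L_{4/3-\varepsilon}$. P.-L.~Lions \cite{Lions} reached the weak space $L^{4/3,\infty}$. The inclusion $\nabla^2p\in L_1$ in the whole space comes from \cite{CLMS}. A.~Vasseur \cite{Vas}, and K.~Choi and A.~Vasseur \cite{CV}, obtained local bounds for derivatives of order $k$ with exponents below $4/(k+1)$, and then of weak type at this exponent. A.~Vasseur and J.~Yang \cite{VY} proved that suitable weak solutions satisfy $\nabla^2v\in L^{4/3,r}_{loc}$ for every $r>4/3$, which leaves out the Lebesgue space $r=4/3$. Theorem \ref{Main3} gives this endpoint, and the corresponding strong bounds for all orders between $1$ and $3$, without the assumption of suitability. Orders $k\ge3$, which those papers also treat, are not considered here.

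Under the no-slip condition the wall produces vorticity at a rate given by the tangential gradient of the pressure, and the arguments of \cite{Con}, \cite{Lions} do not control this source. Bounds for averages of $\om$ on the wall were found in \cite{VY2}. To our knowledge, the estimates of Theorem \ref{Main1} were not known in this setting, and $5/4$ remained the best space-time exponent for $\nabla^2v$ up to the boundary.

The question of an $L_{1,\infty}$ bound for $\om$ is also suggested by the treatment of the induction equation by V.~Vyalov and T.~Shilkin \cite[Section 6]{VS}. They regard the magnetic field $H$ as a solution of the heat equation with right-hand side $\div(v\otimes H-H\otimes v)$ and boundary conditions $H_\nu=0$, $(\rot H)_\tau=0$. They bound $H$ in $L_{1,\infty}$ near the wall and split it into a caloric function and a heat potential. The velocity enters their bound for the potential only through $\nabla v$, because $v$ vanishes on the wall. We use a similar splitting for $H=\om$, with two differences. First, $\om$ satisfies only the first of the two boundary conditions, and the defect in the second requires a new estimate for the trace of the pressure. Second, we perform the splitting in the frame of a single fluid particle, so that the relative velocity vanishes at the point under consideration. The use of moving frames in this problem is due to \cite{Vas}, and the use of maximal functions along trajectories follows \cite{CDL}.

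\medskip
Section 3 is devoted to the pressure on the boundary, and Section 4 to the heat equation for the vorticity. In Section 5 we integrate along trajectories and obtain Theorem \ref{Main1}. In Section 6 we choose the time scale of the splitting and prove Theorems \ref{Main2} and \ref{Main3}. Until the last proof, $\Om$ is bounded and $(v,p)$ is as in Theorem \ref{Known}.

\section{Linear Estimate for the Pressure \\ on the Boundary}

Let $\nabla_S$, $\div_S$, $\Delta_S$ be the gradient, divergence and Laplacian of the surface $S$, and let $\La=(1-\Delta_S)^{1/2}$. By the standard heat kernel bounds on a closed manifold (see \cite{Gre}), the kernel $Z$ of $e^{-\si\La^2}$ satisfies, for all $\si>0$,
\begin{equation}
|\nabla_y^i\nabla_z^jZ(y,z,\si)|\le c\,\si^{-\frac{2+i+j}2}\,e^{-\frac\si2}\,e^{-\frac{|y-z|^2}{c\si}}.
\label{Z}
\end{equation}
We put
$$
P=p|_{S},\qquad P_r=\La^2e^{-r^2\La^2}P,\qquad d(x)=\operatorname{dist}(x,S).
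$$

\begin{theorem}\label{Pressure}
The trace of the pressure satisfies
$$
\int_0^\infty\|P_r\|_{L_1(S_T)}\,dr\le c\,\E.
$$
\end{theorem}

Besides Theorem \ref{Known}, the only property of $f$ we need is a consequence of the Hardy inequality:
\begin{equation}
\|f/d\|_{L_1(Q_T)}\le\|v/d\|_{L_2(Q_T)}\|\nabla v\|_{L_2(Q_T)}\le c\,\E.
\label{Hardy}
\end{equation}
As in Ukai's solution formula for the half-space \cite{Ukai}, we use the fact that the normal velocity satisfies two boundary conditions.

\proofof{Theorem \ref{Pressure}}

\step1 Near $S$ we use the coordinates $x=y-s\nu(y)$, where $y\in S$ and $0<s=d(x)<2s_0$. Then $dx=\gamma\,dyds$ with a smooth $\gamma=1+O(s)$. Let $N=\nabla d$. Fix a smooth $\chi(s)$ equal to $1$ for $s\le s_0$ and to $0$ for $s\ge\frac32s_0$. The functions
$$
w=\chi\,v\cdot N,\qquad \tilde p=\chi p
$$
are defined on $S\times\R_+\times\R_+$ after extension by zero in $s$.

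The field $W=f-\nabla p=\cd_tv-\Delta v$ is solenoidal. In our coordinates this reads
$$
\cd_s(\gamma\,W\cdot N)+\div_S(\gamma W')=0,
$$
where $W'$ is the tangential part of $W$ pulled back to $S$. Set
$$
G_3=\chi(\cd_sp+\gamma\,W\cdot N),\qquad G'=\chi(\nabla_Sp+\gamma W').
$$
Then, in the sense of distributions,
\begin{equation}
(\cd_s^2-\La^2)\tilde p=\cd_sG_3+\div_SG'+G_0,\qquad |G_0|\le c\,(|p|+|\nabla p|+|f|).
\label{Eq_p}
\end{equation}
The pressure terms in $G_3$ and $G'$ cancel at $s=0$. Hence
\begin{equation}
|G_3-\chi f\cdot N|\le cs\,(|f|+|\nabla p|),\qquad |G_3|+|G'|\le c\,(|f|+s|\nabla p|).
\label{G}
\end{equation}

\step2 The tangential derivatives $\nabla'v$ have zero trace on $S$. Since $\div v=0$, it follows that
\begin{equation}
w|_{s=0}=\cd_sw|_{s=0}=0.
\label{Two}
\end{equation}
Multiplying the momentum equation by $\chi N$ we find
\begin{equation}
\cd_tw-\cd_s^2w+\La^2w+\cd_s\tilde p=G_3+F,
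\label{Eq_w}
\end{equation}
where
$$
F=(\chi f\cdot N-G_3)+(\Delta-\cd_s^2-\Delta_S)w+w+\chi'p-2\,\cd_kv\cdot\cd_k(\chi N)-v\cdot\Delta(\chi N).
$$
The operator $\Delta-\cd_s^2-\Delta_S$ is the sum of $(\Delta d)\cd_s$ and a second order operator with coefficients $O(s)$. Also $(N\cdot\nabla)N=0$, so $\cd_kv\cdot\cd_kN$ contains only $\nabla'v$. Therefore
$$
|F|\le cs\,\big(|\nabla^2v|+|\nabla v|+|\nabla p|+|p|+|f|\big)+c\,\big(|v|+|\nabla'v|+|\cd_sw|\big).
$$
The last three functions belong to $W^{1,0}_{5/4}$ and have zero trace. By the Hardy inequality, Theorem \ref{Known}, (\ref{Hardy}) and (\ref{G}),
\begin{equation}
\Big\|\frac Fs\Big\|_{L_{5/4}}+\|G_0\|_{L_{5/4}}+\Big\|\frac{|G_3|+|G'|}s\Big\|_{L_1}+\Big\|\frac{w_0}s\Big\|_{L_2(S\times\R_+)}\le c\,\E.
\label{Data}
\end{equation}
Here $w_0=w|_{t=0}$, and the first three norms are taken over $S\times\R_+\times(0,T)$. To account for the initial value we put $F_*=F+w_0\,\delta(t)$, where $\delta$ is the Dirac measure.

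\step3 Fix an eigenfunction of $\La$ with eigenvalue $\la\ge1$, and a number $z>0$. Put $\mu=\sqrt{z+\la^2}$. A hat will denote the integral over $S\times\R_+$ against this eigenfunction times $e^{-zt}$. Let $u(s)$ be the transform of $\tilde p$, so that $u(0)=\hat P$, and let $I=\int_0^\infty e^{-\mu s}u\,ds$.

Equation (\ref{Eq_w}) becomes $(\mu^2-\cd_s^2)\hat w+u'=\hat G_3+\hat F_*$. We integrate it against $e^{-\mu s}$. The terms with $\hat w$ disappear by (\ref{Two}), and
$$
\mu I-\hat P=\int_0^\infty e^{-\mu s}(\hat G_3+\hat F_*)\,ds.
$$
Next we test the transform of (\ref{Eq_p}) with
$$
\psi(s)=\frac{e^{-\la s}-e^{-\mu s}}{\mu-\la}=\int_0^se^{-\la(s-s')}e^{-\mu s'}\,ds'.
$$
This function satisfies $\psi(0)=0$, $\psi'(0)=1$ and $\psi''-\la^2\psi=-(\mu+\la)e^{-\mu s}$. With $G_*=\div_SG'+G_0$ we get
$$
\hat P-(\mu+\la)I=\int_0^\infty(\psi\,\hat G_*-\psi'\hat G_3)\,ds.
$$
We eliminate $I$ and use the identities
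$$
\mu\psi=e^{-\la s}-e^{-\mu s}+\la\psi,\qquad \mu\psi'=(\mu+\la)e^{-\mu s}-\la e^{-\la s}-\la^2\psi.
$$
The result is
\begin{equation}
\la\hat P=-\int_0^\infty\Big[(\mu+\la)e^{-\mu s}\hat F_*+(\la e^{-\la s}+\la^2\psi)\hat G_3+(e^{-\la s}-e^{-\mu s}+\la\psi)\hat G_*\Big]ds.
\label{Formula}
\end{equation}

\step4 Let $\kappa(s,\tau)=(4\pi)^{-1/2}s\,\tau^{-3/2}e^{-s^2/4\tau}$, so that $\int_0^\infty\kappa(s,\tau)e^{-\mu^2\tau}d\tau=e^{-\mu s}$. The functions $e^{-\la s}$, $e^{-\mu s}$, $\mu e^{-\mu s}$, $\psi(s)$ are the symbols of the operators
$$
\Pi_s=\int_0^\infty\kappa(s,\tau)e^{-\tau\La^2}d\tau,\qquad
(E_s\varphi)(t)=\int_0^t\kappa(s,\tau)e^{-\tau\La^2}\varphi(t-\tau)\,d\tau,
$$
$$
E_s'=-\cd_sE_s,\qquad R_s=\int_0^s\Pi_{s-s'}E_{s'}\,ds'.
$$
None of them uses future values of its argument, so they act in $L_1(S_T)$.

For $j\ge0$ we have the following bounds for operator norms in $L_1$:
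$$
\|\La^je^{-\si\La^2}\|+\si^{1/2}\|\La^je^{-\si\La^2}\div_S\|\le c\,\si^{-j/2}e^{-\si/2}.
$$
For even $j$ they follow from (\ref{Z}). For odd $j$ one uses in addition the formula $\La^{-1}=\pi^{-1/2}\int_0^\infty\tau^{-1/2}e^{-\tau\La^2}d\tau$. Moreover, by scaling,
$$
\int_0^\infty\big(\kappa+s|\cd_s\kappa|\big)\,\tau^{-j/2}\,d\tau=c\,s^{-j}.
$$
Consequently, if $\mathcal K$ is any of $\Pi_s$, $E_s$, $sE'_s$, $s^{-1}R_s$, then
\begin{equation}
\|\La^je^{-r^2\La^2}\mathcal K\|+(r+s)\|\La^je^{-r^2\La^2}\mathcal K\div_S\|\le c\,(r+s)^{-j}e^{-r^2/2}.
\label{Op}
\end{equation}
For $R_s$ we used that one of the numbers $s'$, $s-s'$ is at least $s/2$. The operators $E_s$ and $E'_s$ are convolutions in time with integrable kernels, so the same bounds apply to their action on $w_0\,\delta(t)$.

\step5 By (\ref{Formula}) and the uniqueness of the Laplace transform,
$$
P_r=-\int_0^{2s_0}\La e^{-r^2\La^2}\Big[(E_s'+\La E_s)F_*+(\La\Pi_s+\La^2R_s)G_3+(\Pi_s-E_s+\La R_s)G_*\Big]ds.
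$$
For fixed $s$ let $[\,\cdot\,]$ denote the norm in $L_1(S_T)$, and put $[F_*]=[F]+\|w_0(\cdot,s)\|_{L_1(S)}$. Then (\ref{Op}) gives
$$
\|P_r\|_{L_1(S_T)}\le c\,e^{-r^2/2}\int_0^{2s_0}\Big(\frac{s^{-1}[F_*]+[G_0]}{r+s}+\frac{[G_3]+[G']}{(r+s)^2}\Big)ds.
$$
The integral of the right-hand side over $r\in(0,\infty)$ does not exceed
$$
c\int_0^{2s_0}\Big((1+|\ln s|)\big(s^{-1}[F_*]+[G_0]\big)+s^{-1}\big([G_3]+[G']\big)\Big)ds.
$$
The logarithm multiplies only those terms of (\ref{Data}) whose exponent is greater than $1$. By the H\"older inequality the last integral is at most $c\,\E$. This proves Theorem \ref{Pressure}.

\begin{corollary}\label{Cor_g}
For $x'\in S$ put
$$
g(x',t)=\int_0^\infty\!\!\int_S\frac{r\,|P_r(y,t)|}{(r+|x'-y|)^3}\,dy\,dr.
$$
Then
\begin{equation}
\|g\|_{L_1(S_T)}+\|P\|_{L_1(0,T;B^1_1(S))}\le c\,\E.
\label{g}
\end{equation}
Moreover, for a.e. $t$ the following holds. If $x'\in S$, $\si>0$, $L\ge1$, and a smooth tangent field $\varphi$ satisfies
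$$
|\varphi(y)|+\si^{1/2}|\div_S\varphi(y)|\le\si^{-1}e^{-\frac{|y-x'|^2}{L\si}}\quad\mbox{on }S,
$$
then
\begin{equation}
\Big|\int_SP(y,t)\div_S\varphi(y)\,dy\Big|\le c(L)\,g(x',t).
\label{Grand}
\end{equation}
\end{corollary}

\noindent{\bf Proof:} The area of $S\cap B(y,\rho)$ is at most $c\rho^2$. Hence $\int_Sr(r+|x'-y|)^{-3}dx'\le c$, and the bound for $g$ follows from Theorem \ref{Pressure}. Next,
\begin{equation}
P=4\int_0^\infty r\,e^{-r^2\La^2}P_r\,dr.
\label{Rep}
\end{equation}
By (\ref{Z}) the integrand has norm at most $cr\|P_r\|_{L_1(S)}$ in $L_1(S)$, and at most $cr^{-1}\|P_r\|_{L_1(S)}$ in $W^2_1(S)$. By interpolation its norm in $B^1_1(S)$ is at most $c\|P_r\|_{L_1(S)}$. This gives (\ref{g}).

Finally, (\ref{Z}) implies
$$
|e^{-r^2\La^2}\div_S\varphi|(y)\le c(L)\,(r^2+\si)^{-3/2}e^{-\frac{|y-x'|^2}{c(L)(r^2+\si)}}\le\frac{c(L)}{(r+|y-x'|)^3}.
$$
Here for $r^2\le\si$ we use the bound for $\div_S\varphi$, and for $r^2>\si$ we first move the derivative onto the kernel. Together with (\ref{Rep}) this yields (\ref{Grand}).

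\section{The Heat Equation for the Vorticity}

Let $\Ga(x,y,\si)$ be the Green matrix of the problem
\begin{equation}
\cd_\si H=\Delta H\quad\mbox{in }\Om,\qquad H\cdot\nu=0,\quad\nu\times\rot H=0\quad\mbox{on }S.
\label{Heat}
\end{equation}
This is a self-adjoint parabolic boundary value problem, namely the heat equation for $1$-forms with absolute boundary conditions. The matrix $\Ga$ is smooth on $\bar\Om\times\bar\Om\times(0,\infty)$ and $\Ga(x,y,\si)=\Ga(y,x,\si)^T$. For $0<\si\le T+1$
\begin{equation}
|\nabla_x^i\nabla_y^j\Ga(x,y,\si)|\le c\,\si^{-\frac{3+i+j}2}e^{-\frac{|x-y|^2}{c\si}},
\label{Gauss}
\end{equation}
see \cite{EI}, \cite{Gre}. (The bounds with $j>0$ follow from those with $j=0$ by symmetry and the semigroup property.) We first measure how far $\Ga$ is from being translation invariant.

\begin{theorem}\label{Translation}
For $k\ge0$ and $0<\si\le T+1$
$$
|\nabla_x^k(\nabla_x+\nabla_y)\Ga(x,y,\si)|\le\frac c{d(x)}\,\si^{-\frac{3+k}2}e^{-\frac{|x-y|^2}{c\si}}.
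$$
\end{theorem}

\noindent{\bf Proof:} Write $d=d(x)$. If $\si\ge d^2$ or $|x-y|\ge d/2$, the claim follows from (\ref{Gauss}). So let $\si<d^2$ and $|x-y|<d/2$.

Let $\Ga_0(x-y,\si)$ be the heat kernel of $\R^3$ times the unit matrix. It is annihilated by $\nabla_x+\nabla_y$. The difference $\Ga-\Ga_0$, extended by zero to $\si\le0$, is annihilated by $2\cd_\si-\Delta_x-\Delta_y$ in $\mathcal D'(\Om\times\Om\times\R)$, so it is smooth there. For fixed $x$, each of its spatial derivatives of order $k+1$ is caloric in $(y,\si)$ and vanishes at $\si=0$. By (\ref{Gauss}), on the sphere $|y-x|=d/2$ and at times up to $\si$ such a derivative is bounded by $c\,d^{-4-k}e^{-d^2/c\si}$. The maximum principle gives the same bound inside the sphere. This proves Theorem \ref{Translation}.

\medskip
We extend $v$ by zero outside $\Om$ and define
$$
M(x,t)=\sup_{\rho>0}\Big(\frac1{|B(x,\rho)|}\int_{B(x,\rho)}|\nabla v(y,t)|^{3/2}dy\Big)^{2/3}.
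$$
The maximal theorem in $L_{4/3}$ gives
\begin{equation}
\int_0^T\!\!\int_{\R^3}M^2\,dxdt\le c\int_{Q_T}|\nabla v|^2\,dxdt.
\label{M}
\end{equation}
Let $x$ be a Lebesgue point of $v(\cdot,t)\in V$. Summing the Sobolev--Poincar\'e inequality over the balls $B(x,2^{-j}\rho)$ we obtain
\begin{equation}
\Big(\rho^{-3}\int_{B(x,\rho)}|v(y,t)-v(x,t)|^3dy\Big)^{1/3}\le c\,\rho\,M(x,t).
\label{Poincare}
\end{equation}
For $\rho=2d(x)$ a fixed portion of the ball lies outside $\Om$, where $v=0$. Hence
\begin{equation}
|v(x,t)|\le c_0\,d(x)\,M(x,t).
\label{Pointwise}
\end{equation}

Now we introduce the caloric extension of the vorticity. If $\Ga_i$ is the $i$-th row of $\Ga$, we put
$$
U_i(x,\si,t)=\int_\Om\rot_y\Ga_i(x,y,\si)\cdot v(y,t)\,dy.
$$
This function is smooth in $(x,\si)$ and absolutely continuous in $t$. Whenever $v(\cdot,t)\in V$ we have $U=\int_\Om\Ga\om\,dy$, so that $U(\cdot,\cdot,t)$ solves (\ref{Heat}) with initial value $\om(\cdot,t)$.

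\begin{theorem}\label{Transport}
Let $k\ge0$ and $K\ge1$. For a.e. $(x,t)\in Q_T$, all $\si\in(0,T+1]$ and all $x'\in S$ with $|x-x'|\le Kd(x)$ we have
\begin{equation}
|\nabla^kU(x,\si,t)|\le c\,\si^{-\frac k2}M(x,t),
\label{Trivial}
\end{equation}
\begin{equation}
\big|\big(\cd_t+v(x,t)\cdot\nabla-\cd_\si\big)\nabla^kU\big|\le c\,\si^{-\frac k2}M^2(x,t)+c\,\si^{-\frac{k+1}2}e^{-\frac{d^2(x)}{c\si}}g(x',t).
\label{Key}
\end{equation}
Here $c$ depends also on $k$ and $K$.
\end{theorem}

\proofof{Theorem \ref{Transport}}

\step1 Inequality (\ref{Trivial}) follows from (\ref{Gauss}) by summation over the balls $B(x,2^j\sqrt\si)$, $j\ge0$.

\step2 Let $\psi(y)$ be a derivative of order $k$ in $x$ of a row of $\Ga$, and let $u=\int_\Om\om\cdot\psi\,dy$ be the corresponding component of $\nabla^kU$. By symmetry, $\psi$ satisfies (\ref{Heat}) in the variables $(y,\si)$. Since $v(\cdot,t)\in V$,
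\begin{equation}
\int_\Om\om\cdot\nabla\phi\,dy=0\qquad\mbox{for all }\phi\in C^\infty(\bar\Om).
\label{Orth}
\end{equation}
We multiply the equation $\cd_tv=-\rot\om+v\times\om-\nabla(p+\frac12|v|^2)$ by $\rot\psi$ and integrate. The condition $\nu\times\rot\psi=0$ and (\ref{Orth}) give
$$
-\int_\Om\rot\om\cdot\rot\psi\,dy=\int_\Om\om\cdot\Delta\psi\,dy=\cd_\si u.
$$
As $\nu\cdot\rot\psi=\div_S(\psi\times\nu)$ on $S$, we arrive at
$$
(\cd_t-\cd_\si)u=\int_\Om(v\times\om)\cdot\rot\psi\,dy-\int_SP\div_S(\psi\times\nu)\,dy.
$$
For a constant vector $b$ one has $(b\times\om)\cdot\rot\psi=\om\cdot(b\cdot\nabla_y)\psi-\om\cdot\nabla_y(b\cdot\psi)$. Using (\ref{Orth}) once more, we get
\begin{equation}
\begin{gathered}
(\cd_t+b\cdot\nabla_x-\cd_\si)u=\int_\Om\big((v-b)\times\om\big)\cdot\rot\psi\,dy\\
+\int_\Om\om\cdot\big(b\cdot(\nabla_x+\nabla_y)\big)\psi\,dy-\int_SP\div_S(\psi\times\nu)\,dy.
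\end{gathered}
\label{Identity}
\end{equation}

\step3 Take $b=v(x,t)$. By (\ref{Poincare}) and the H\"older inequality,
$$
\rho^{-3}\int_{B(x,\rho)}|v-b|\,|\om|\,dy\le c\,\rho\,M^2(x,t).
$$
Hence, by (\ref{Gauss}), the first integral in (\ref{Identity}) is at most $c\,\si^{-k/2}M^2$ in absolute value. By Theorem \ref{Translation} and (\ref{Pointwise}), the second is at most $c\,|b|\,d^{-1}\si^{-k/2}M\le c\,\si^{-k/2}M^2$.

For $y\in S$ we have $d(x)\le|x-y|$, and therefore $|x'-y|\le(K+1)|x-y|$. So (\ref{Gauss}) gives, on $S$,
$$
|\psi|+\si^{1/2}|\rot\psi|\le c\,\si^{-\frac{k+1}2}e^{-\frac{d^2(x)}{c\si}}\cdot\si^{-1}e^{-\frac{|y-x'|^2}{c\si}}.
$$
We estimate the third integral by (\ref{Grand}). This proves Theorem \ref{Transport}.

\section{Estimates along Trajectories and \\ the Proof of Theorem \ref{Main1}}

The extended field $v\in L_2(0,T;W^1_2(\R^3))$ is solenoidal. By the theorem of DiPerna and Lions \cite{DL} it has a flow $X(a,t)$ with the following properties. For a.e. $a$ the curve $X(a,\cdot)$ is absolutely continuous, $X(a,0)=a$ and $\cd_tX=v(X,t)$ a.e. For each $t$ the map $X(\cdot,t)$ preserves the Lebesgue measure. In particular, almost every trajectory meets a given null set of space-time only for a null set of times.

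Put $m(a,t)=M(X(a,t),t)$. By (\ref{M}),
\begin{equation}
\int_\Om\int_0^Tm^2\,dt\,da\le c\int_{Q_T}|\nabla v|^2\,dxdt.
\label{m}
\end{equation}
Below we often omit the argument $a$. By (\ref{Pointwise}), $|\cd_tX|\le c_0\,d(X)\,m$ as long as $X\in\Om$. The Gronwall lemma shows that almost every trajectory starting in $\Om$ stays there. So $X(\cdot,t)$ preserves the Lebesgue measure of $\Om$.

Denote by $\bar x$ the point of $S$ nearest to $x$; it is unique for a.e. $x$. The same differential inequality gives a constant $K=K(c_0)$ with the following property. If $x=X(t)$ and $\int_{t-h}^tm\,d\tau\le1$, then for $0\le\tau\le h$
\begin{equation}
d(X(t-\tau))\ge d(x)/K,\qquad |X(t-\tau)-\bar x|\le K\,d(X(t-\tau)).
\label{Stay}
\end{equation}
We fix this $K$ in Theorem \ref{Transport}. Note also that the map $(y,s)\mapsto y-s\nu(y)$ has a bounded Jacobian on $S\times(0,\operatorname{diam}\Om)$. By the area formula, for $\phi\ge0$,
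\begin{equation}
\int_\Om\phi(\bar x,d(x))\,dx\le c\int_S\int_0^\infty\phi(y,s)\,ds\,dy.
\label{Area}
\end{equation}

\begin{theorem}\label{Splitting}
For a.e. $a\in\Om$, all $0<h\le t\le T$ and all $\si\in(0,1]$,
\begin{equation}
\begin{gathered}
|\nabla^kU(X(t),\si,t)|\le|\nabla^kU(X(t-h),\si+h,t-h)|+c\int_0^h\frac{m^2(t-\tau)}{(\si+\tau)^{k/2}}\,d\tau\\
+\ c\int_0^h(\si+\tau)^{-\frac{k+1}2}\,e^{-\frac{d^2(X(t-\tau))}{c(\si+\tau)}}\,g(x'_\tau,t-\tau)\,d\tau.
\end{gathered}
\label{Duhamel}
\end{equation}
Here $x'_\tau\in S$ is any measurable family with $|X(t-\tau)-x'_\tau|\le Kd(X(t-\tau))$.
\end{theorem}

\noindent{\bf Proof:} The map $t\mapsto v(\cdot,t)$ is absolutely continuous with values in $L_{5/4}(\Om)$, and $\Ga$ is smooth for positive times. Hence $\tau\mapsto\nabla^kU(X(t-\tau),\si+\tau,t-\tau)$ is absolutely continuous, and its derivative equals $-(\cd_t+v\cdot\nabla-\cd_\si)\nabla^kU$ a.e. It remains to integrate (\ref{Key}).

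\medskip
The first two terms on the right of (\ref{Duhamel}) correspond to the caloric function and the heat potential of \cite{VS}. The third is the contribution of the wall.

\proofof{Theorem \ref{Main1}}

\step1 In (\ref{Duhamel}) take $k=0$ and $h=t$, and let $x'_\tau$ be the point of $S$ nearest to $X(t-\tau)$. We integrate over $a\in\Om$ and use the invariance of the measure, (\ref{Area}), and the bound $\int_0^\infty\si^{-1/2}e^{-s^2/c\si}ds\le c$. This gives
$$
\|U(\cdot,\si,t)\|_{L_1(\Om)}\le\|U(\cdot,\si+t,0)\|_{L_1(\Om)}+c\|m\|^2_{L_2(Q_T)}+c\|g\|_{L_1(S_T)}.
$$
By (\ref{Gauss}) the first term is at most $c\|\rot v_0\|_{L_1(\Om)}$. So the right-hand side is at most $c\,\E$, by (\ref{m}) and (\ref{g}). For a.e. $t$ we have $U(\cdot,\si,t)\to\om(\cdot,t)$ in $L_2(\Om)$ as $\si\to0$. The bound for the vorticity follows.

\step2 For the pressure we use three known facts.
\begin{itemize}
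\item[(i)] If $v\in W^1_2(\R^3)$ is solenoidal, then $p_0=(-\Delta)^{-1}\div\div(v\otimes v)$ satisfies $\|p_0\|_{L_3}+\|\nabla p_0\|_{L_{3/2}}+\|\nabla^2p_0\|_{L_1}\le c\|\nabla v\|^2_{L_2}$, see \cite{CLMS}, \cite{Lions}.
\item[(ii)] The trace operator is bounded from $W^2_1(\Om)$ to $B^1_1(S)$. This is Uspenskii's theorem, see \cite{MR}.
\item[(iii)] The harmonic extension is bounded from $B^1_1(S)$ to $B^2_1(\Om)\subset W^2_1(\Om)$, see \cite{FR}.
\end{itemize}
We apply (i) to the extended field $v(\cdot,t)$. The function $p-p_0\in W^1_{5/4}(\Om)$ is harmonic, so it is the harmonic extension of its trace. Hence, for a.e. $t$,
$$
\|\nabla^2p\|_{L_1(\Om)}\le c\,\|\nabla v\|^2_{L_2(\Om)}+c\,\|P\|_{B^1_1(S)}.
$$
We integrate in time and use (\ref{g}). This proves Theorem \ref{Main1}.

\section{Choice of the Time Scale and \\ Estimates of Higher Derivatives}

If the integrals in (\ref{Duhamel}) are bounded by maximal functions in time, only estimates of weak type result, because $m^2$ and $g$ are merely integrable. We use instead the following one-dimensional inequality. Its proof is related to the counting arguments for $BV$ functions in \cite{CDDD}. From now on $q\in(1,2)$ is fixed.

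\begin{theorem}\label{OneD}
Let $\al>0$ and $0\le\varphi\in L_1(\R)$. Put $\Phi(A)=\min\{A^q,A^{2/3}\}$ and
$$
A(t,h)=h^\al\int_{t-h}^t\varphi(\tau)\,d\tau,\qquad J(t)=\int_0^\infty\Phi(A(t,h))\,\frac{dh}{h^{2+\al}}.
$$
Then $\|J\|_{L_1(\R)}\le c(q,\al)\,\|\varphi\|_{L_1(\R)}$.
\end{theorem}

\noindent{\bf Proof:} For a dyadic interval $I$ put $A_I=|I|^\al\int_I\varphi$, and let $I'$ be its left neighbour of the same length. If $t\in I$ and $|I|/2<h\le|I|$, then $A(t,h)\le A_I+A_{I'}$. The function $\Phi$ is increasing and $\Phi(2A)\le4\Phi(A)$. Hence
$$
\int_\R J\,dt\le c\sum_I|I|^{-\al}\Phi(A_I)=c\int_\R\varphi(\tau)\sum_{I\ni\tau,\ A_I>0}\min\{A_I^{q-1},A_I^{-1/3}\}\,d\tau.
$$
When $I$ is replaced by its parent, $A_I$ is multiplied by at least $2^\al$. So the inner sum is dominated by two geometric series, uniformly in $\tau$. This proves Theorem \ref{OneD}.

\medskip
With $\varphi$ and $\al$ we associate the scale $\ell(t)=\sup\{h:A(t,h)\le1\}\in(0,\infty]$. Negative powers of $\infty$ are understood as zero. Since $A(t,\cdot)$ is continuous and nondecreasing, $A\le1$ for $h\le\ell$ and $A>1$ for $h>\ell$. Therefore
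\begin{equation}
\ell^{-1-\al}+\int_0^\ell A^q\,\frac{dh}{h^{2+\al}}+\int_\ell^\infty A^{2/3}\,\frac{dh}{h^{2+\al}}\le c\,J(t).
\label{ell}
\end{equation}

\begin{theorem}\label{Square}
The function
$$
\mathcal D(x,t)=\int_0^1\si^{2q-3}\,|\nabla^2U(x,\si,t)|^q\,d\si
$$
satisfies $\|\mathcal D\|_{L_1(Q_T)}\le c\,\E$.
\end{theorem}

\proofof{Theorem \ref{Square}}

\step1 We extend $m$ and $g$ by zero to $t\notin(0,T)$. Denote by $A_1$, $J_1$, $h_1$ the functions $A$, $J$, $\ell$ corresponding to $\varphi=m^2(a,\cdot)$ and $\al=1$. For $y\in S$, denote by $A_2$, $J_2$, $\rho^2$ those corresponding to $\varphi=g(y,\cdot)$ and $\al=\frac12$. We omit the argument $t$ in $A_1$ and $A_2$. By Theorem \ref{OneD}, (\ref{m}) and (\ref{g}),
\begin{equation}
\int_\Om\int_0^TJ_1\,dt\,da+\int_{S_T}J_2\,dy\,dt\le c\,\E.
\label{J}
\end{equation}
For $s>0$ define the wall scale
$$
h_2(y,s,t)=\begin{cases}\rho^2,&s\le\rho,\\ s^2\,A_2(s^2)^{-1/3},&s>\rho.\end{cases}
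$$
From (\ref{ell}) we obtain
\begin{equation}
h_1^{-2}\le cJ_1,\qquad\int_0^\infty h_2^{-2}\,ds=\rho^{-3}+\frac12\int_{\rho^2}^\infty A_2^{2/3}(h)\,\frac{dh}{h^{5/2}}\le cJ_2.
\label{h}
\end{equation}
In Steps 2--5 we fix $(a,t)$ outside a null set and put
$$
x=X(a,t),\qquad y=\bar x,\qquad s=d(x),\qquad h_*=\min\{h_1,h_2\}.
$$
For functions of $\si$ we use the norm
$$
\|Y\|_*=\Big(\int_0^\infty\si^{2q-3}|Y|^q\,d\si\Big)^{1/q}=\|\si^{2-2/q}\,Y\|_{L_q(d\si/\si)}.
$$

\step2 For $\si\ge h_*$ we do not need the equation. By (\ref{Trivial}) and the Young inequality, these values of $\si$ contribute to $\mathcal D(x,t)$ at most
\begin{equation}
c\,m^q(t)\int_{h_*}^\infty\si^{q-3}d\si\le c\,m^q(t)\,h_*^{q-2}\le c\,\big(m^2(t)+h_*^{-2}\big).
\label{Large}
\end{equation}

\step3 Let $\si<\min\{h_*,1\}$. For $h\le\min\{h_*,t\}$ we have
$$
\int_{t-h}^tm\,d\tau\le A_1^{1/2}(h)\le1.
$$
So (\ref{Stay}) holds, and we may apply (\ref{Duhamel}) with $k=2$ and $x'_\tau\equiv y$.

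If $h_*>t$, we take $h=t$. If $h_*\le t$, then $\int_{t-h_*}^tm^2d\tau\le h_*^{-1}$. In this case we choose $h\in(h_*/2,h_*)$ so that $m(t-h)\le2/h_*$ and (\ref{Trivial}) holds at $(X(t-h),t-h)$. The first term on the right of (\ref{Duhamel}) is then at most $ch_*^{-2}$. In both cases
\begin{equation}
|\nabla^2U(x,\si,t)|\le|\nabla^2U(a,\si+t,0)|+c\,\big(h_*^{-2}+I_1+I_2\big),
\label{Small}
\end{equation}
where
$$
I_1=\int_0^{h_1}\frac{m^2(t-\tau)}{\si+\tau}\,d\tau,\qquad
I_2=\int_0^{h_2}(\si+\tau)^{-\frac32}\,e^{-\frac{s^2}{c(\si+\tau)}}\,g(y,t-\tau)\,d\tau.
$$

\step4 Integration by parts gives
$$
I_1\le h_1^{-2}+Y_1(\si),\qquad Y_1(\si)=\int_0^{h_1}\frac{A_1(\tau)}{(\si+\tau)^2}\,\frac{d\tau}\tau.
$$
The kernel $\si^{2-2/q}\tau^{2/q}(\si+\tau)^{-2}$ depends only on $\si/\tau$. Since $q>1$, it decays like a power both at $0$ and at $\infty$. By the Young inequality on the multiplicative group it defines a bounded operator in $L_q(d\tau/\tau)$. Applying this operator to $\tau^{-2/q}A_1(\tau)$ on $(0,h_1)$ and using (\ref{ell}), we find
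\begin{equation}
\|Y_1\|_*^q\le c\int_0^{h_1}A_1^q(\tau)\,\frac{d\tau}{\tau^3}\le cJ_1.
\label{Y1}
\end{equation}

\step5 We claim that
\begin{equation}
I_2\le c\,\big(h_2^{-2}+Y_2(\si,s)\big),\qquad Y_2(\si,s)=\int_0^{\rho^2}\frac{\tau^{1/2}A_2(\tau)}{(\si+\tau+s^2)^{5/2}}\,\frac{d\tau}\tau.
\label{I2}
\end{equation}
If $s\le\rho$, we bound the kernel in $I_2$ by $c(\si+\tau+s^2)^{-3/2}$ and integrate by parts. The boundary term is at most $c\rho^{-4}=ch_2^{-2}$.

If $s>\rho$, then $h_2\le s^2$ and $\si+\tau\le2h_2$. The kernel in $I_2$ is therefore at most
$$
c\,s^{-3}(h_2/s^2)^3=c\,s^{-3}/A_2(s^2).
$$
On the other hand, $\int_0^{h_2}g(y,t-\tau)\,d\tau\le A_2(s^2)/s$. Hence $I_2\le cs^{-4}\le ch_2^{-2}$, and (\ref{I2}) is established.

By the Minkowski inequality,
$$
\Big(\int_0^\infty Y_2^q(\si,s)\,ds\Big)^{1/q}\le c\int_0^{\rho^2}(\si+\tau)^{-\frac52+\frac1{2q}}\,\tau^{\frac12}A_2(\tau)\,\frac{d\tau}\tau.
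$$
The kernel $\si^{2-\frac2q}\,\tau^{\frac12+\frac3{2q}}(\si+\tau)^{-\frac52+\frac1{2q}}$ again depends only on $\si/\tau$ and decays like a power at both ends. As in Step 4,
\begin{equation}
\int_0^\infty\|Y_2(\cdot,s)\|_*^q\,ds\le c\int_0^{\rho^2}A_2^q(\tau)\,\frac{d\tau}{\tau^{5/2}}\le cJ_2.
\label{Y2}
\end{equation}

\step6 Since $q>1$, we have $h_*^{-2q}\int_0^{h_*}\si^{2q-3}d\si\le ch_*^{-2}$. Combining (\ref{h})--(\ref{I2}) we arrive at
\begin{equation}
\begin{gathered}
\mathcal D(X(a,t),t)\le c\int_0^1\si^{2q-3}|\nabla^2U(a,\si+t,0)|^q\,d\si+c\,\big(m^2+J_1\big)(a,t)\\
+\ c\,\big(h_2^{-2}+\|Y_2\|_*^q\big)(\bar x,d(x),t),\qquad x=X(a,t).
\end{gathered}
\label{Final}
\end{equation}
We integrate over $(a,t)\in Q_T$. On the left and in the last term we pass to the variable $x$. By (\ref{Area}), (\ref{h}) and (\ref{Y2}), the last term contributes at most $c\|J_2\|_{L_1(S_T)}$. So the last two terms together contribute at most $c\,\E$, by (\ref{m}) and (\ref{J}). By (\ref{Gauss}) the first term contributes at most
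$$
c\,\|\rot v_0\|^q_{L_q(\Om)}\int_0^T\!\!\int_0^1\frac{\si^{2q-3}}{(\si+t)^q}\,d\si\,dt\le c\,\E\int_0^Tt^{q-2}\,dt\le c\,\E.
$$
This proves Theorem \ref{Square}.

\proofof{Theorem \ref{Main2}} Fix $t$ with $v(\cdot,t)\in V$, and write $U(\si)=U(\cdot,\si,t)$. We decompose $\om=(\om-U(\si))+U(\si)$. Since $\cd_\si U=\Delta U$ and $\|U(\si)\|_{L_2}\le\|\om\|_{L_2}$, the $K$-functional of $\om$ for the couple $(L_q(\Om),W^2_q(\Om))$ at $\si\le1$ does not exceed
$$
c\int_0^\si\|\nabla^2U(\tau)\|_{L_q(\Om)}\,d\tau+c\,\si\|\nabla^2U(\si)\|_{L_q(\Om)}+c\,\si\|\om\|_{L_2}.
$$
Take $\be=2/q-1\in(0,1)$, so that $(1-\be)q-1=2q-3$. Then (\ref{Besov}) and the Hardy inequality give
\begin{equation}
\|\om(\cdot,t)\|^q_{B^{4/q-2}_q(\Om)}\le c\int_\Om\mathcal D(x,t)\,dx+c\,\|\om(\cdot,t)\|_{L_2}^q.
\label{om}
\end{equation}
The velocity solves the problem $-\Delta v=\rot\om$, $v|_S=0$. The solution operator $\om\mapsto v$ is bounded from $L_q$ to $W^1_q$ and from $W^2_q$ to $W^3_q$. By (\ref{Besov}) it is bounded from $B^{4/q-2}_q$ to $B^{4/q-1}_q$. Thus (\ref{Scale}) follows from (\ref{om}) and Theorem \ref{Square}. For $q=4/3$ the imbedding in (\ref{Besov}) gives (\ref{43}). This proves Theorem \ref{Main2}.

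\proofof{Theorem \ref{Main3}}

\step1 Now $\Ga=\Ga_0$ and $U=\rot e^{\si\Delta}v$. Estimate (\ref{Gauss}) holds for all $\si>0$ with absolute constants. The fields $\rot\psi$ are solenoidal Schwartz functions, so they are admissible in the definition of a weak solution. That definition also shows that $v$ is absolutely continuous in $t$ with values in $W^{-3}_2(\R^3)$. Hence (\ref{Identity}) holds without its last two integrals. Consequently (\ref{Duhamel}) holds for all $\si>0$ without the wall term.

\step2 We repeat the proof of Theorem \ref{Square} with $h_*=h_1$ and $I_2=0$, taking the integral in $\mathcal D$ over $(0,\infty)$. We obtain (\ref{Final}) without its last term, and therefore
$$
\int_0^T\!\!\int_{\R^3}\mathcal D\,dxdt\le c(q)\int_0^T\!\!\int_{\R^3}|\nabla v|^2dxdt+c(q)\int_0^\infty\tau^{2q-2}\|\nabla^2e^{\tau\Delta}\rot v_0\|^q_{L_q}\,d\tau.
$$
For a solenoidal $u\in L_2(\R^3)$ and $\be<3$, the heat semigroup characterization of Besov spaces states that $\|u\|^q_{\dot B^\be_q}$ is equivalent to
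$$
\int_0^\infty\si^{(3-\be)q/2-1}\|\nabla^2e^{\si\Delta}\rot u\|^q_{L_q}\,d\si.
$$
Using it with $\be=4/q-1$ and $\be=2/q-1$ we get (\ref{Cauchy}).

\step3 If $v_0$ is only in $L_2(\R^3)$, we take $h_*=\min\{h_1,t\}$. Then the case $h_*>t$ never occurs, and the term with the initial data is absent from (\ref{Small}). Thus
$$
\mathcal D(X(a,t),t)\le c\,(m^2+J_1)(a,t)+c\,t^{-2}.
$$
So $\mathcal D$ is integrable over $B'\times(t_0,T)$, where $B'$ is the ball concentric with $B$ of twice the radius. The proof of (\ref{om}) applies with $B'$ in place of $\Om$, and gives $\om\in L_q(t_0,T;B^{4/q-2}_q(B'))$.

Let $v_1$ solve $-\Delta v_1=\rot\om$ in $B'$ with zero boundary values. As above, $v_1\in L_q(t_0,T;B^{4/q-1}_q(B'))$. The difference $v-v_1$ is harmonic in $B'$, so all its derivatives in $B$ are controlled by its norm in $L_q(B')$. This proves Theorem \ref{Main3}.

\end{document}
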